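\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fj}{\mathfrak j}\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}\newcommand{\sG}{\mathcal G}\newcommand{\sK}{\mathcal K}
\newcommand{\sO}{\mathcal O}\newcommand{\sY}{\mathcal Y}\newcommand{\sZ}{\mathcal Z}
\newcommand{\bM}{\mathbb M}\newcommand{\bW}{\mathbb W}\newcommand{\bQ}{\mathbb Q}
\newcommand{\Op}{\on{Op}}\newcommand{\Gr}{\on{Gr}}\newcommand{\Fl}{\on{Fl}}
\newcommand{\QCoh}{\on{QCoh}}\newcommand{\Rep}{\on{Rep}}\newcommand{\Hom}{\on{Hom}}
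\newcommand{\Whit}{\on{Whit}}\newcommand{\Av}{\on{Av}}\newcommand{\res}{\on{res}}
\newcommand{\crit}{\mathrm{crit}}\newcommand{\nv}{\mathrm{naive}}
\newcommand{\gmod}{\widehat{\fg}_{\crit}\text{-}\mathrm{mod}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Affine Beilinson-Bernstein localization beyond regular opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We extend the critical level localization theorem of Raskin and Yang from regular opers to all opers with unipotent monodromy. This includes the conjecture of Frenkel and Gaitsgory for the affine flag variety. The main input holds for every central character, tame or wild: each nonzero Kac-Moody module at critical level is Whittaker generic.
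\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Raskin and Yang \cite{RY} identified critical level Kac-Moody modules with regular central character with Hecke eigensheaves on the affine Grassmannian. Regular opers form a small part of the spectrum $\Op$ of the center. We prove the following extension, whose notation is explained in Section \ref{s:km}.

\begin{theorem}\label{A}
Let $\lambda\in X^*(T)$.
\begin{enumerate}
\item If $\lambda$ is dominant, convolution with the Weyl module of highest weight $\lambda$ induces a t-exact equivalence
\[
D_{\crit}(\Gr_G)\underset{\Rep(\check G)}{\otimes}\QCoh(\Op^{\lambda,\mathrm{reg}})\xrightarrow{\ \sim\ }\gmod_{\Op^{\lambda,\mathrm{reg}}}.
\]
\item If $G$ is adjoint and $\lambda+\rho$ is dominant, convolution with the Verma module of highest weight $w_0\cdot\lambda$ induces an equivalence
\[
D_{\crit}(\Fl_G)\underset{\QCoh(\check\fn/\check B)}{\otimes}\QCoh(\Op^{\lambda,\mathrm{nilp}})\xrightarrow{\ \sim\ }\gmod_{\Op^{\lambda,\mathrm{nilp}}}.
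\]
\end{enumerate}
\end{theorem}

The case $\lambda=0$ of (1) is the main theorem of \cite{RY}. The case $\lambda=0$ of (2) is the localization conjecture of \cite{FGfl}. As $\lambda$ varies, the schemes in (1) contain all opers with trivial underlying local system, and those in (2) contain all opers with regular singularity and unipotent monodromy.

We deduce Theorem \ref{A} from a statement with no hypothesis on the center.

\begin{theorem}\label{B}
Let $M\in\gmod$ be nonzero and bounded below. Then the $G((t))$-subcategory generated by $M$ has nonzero Whittaker invariants. If $M$ is a finitely generated module, there are a field extension $k'/k$ and $g\in G(k'((t)))$ such that $g\cdot M_{k'}$ has nonzero Drinfeld-Sokolov reduction.
\end{theorem}

Integrable modules show that this fails at positive integral level. At critical level it gives an irreducibility statement for every oper $\chi$: any nonzero module with central character $\chi$ produces, by convolution, the simple Whittaker module attached to $\chi$ (Corollary \ref{irred}).

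The closest earlier results are as follows. Frenkel and Gaitsgory proved the case $\lambda=0$ of both parts of Theorem \ref{A} on Iwahori-monodromic objects, and proved full faithfulness in that case \cite{FGgr,FGfl}. Raskin \cite{Ra2} proved (1) for $\lambda=0$ in rank one. For all weights, the $G[[t]]$-equivariant and Iwahori-equivariant categories of modules are described in \cite{GLC2} and in recent work of Nam \cite{Nam}, who also proves a temperedness property of the latter. Modules attached to toral irregular opers are studied by Yi \cite{Yi}.

We do not construct a geometric model for opers whose monodromy is not unipotent or whose singularity is irregular. Nor do we address the exotic t-structure of \cite{FGfl}.

\subsection{Methods}

In \cite{RY}, essential surjectivity is reduced to Iwahori invariants. We reduce it to Whittaker invariants, where both sides are sheaves on a space of opers. Raskin \cite{Ra2} used the same comparison to prove full faithfulness. From \cite{RY} we take a criterion for left t-exactness.

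The proof of Theorem \ref{B} has three steps. We first find in $M$ a type of depth zero relative to a twisted Levi subgroup. We then move this type along a ray in the apartment of that subgroup. At critical level, the condition for crossing a wall depends only on the direction of the wall, so the motion never stops and we reach a regular type. Finally we deform the regular type into a Whittaker character.

The first step adapts the constructions of Yu, Kim and Fintzen \cite{Yu,Kim,Fi}. The same lattices appear in \cite{NY}. Yang \cite{Ya} has announced a finer reduction to twisted Levi subgroups, partly joint with Dhillon and Varshavsky, and we claim no priority for this step. The second step is a form of the numbers game \cite{Mo} in its looping case. The third uses the root exchange method of \cite{MW,GGS}, and is an analogue of the genericity criterion of \cite{DR}.

\subsection{Notation and Background}

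The field $k$ is algebraically closed of characteristic $0$, and $F=k((t))$. We fix a connected reductive group $G\supset B=TN$. We write $I$ for the Iwahori subgroup and $I_0$ for its prounipotent radical. The center of the completed enveloping algebra is $\fZ=\sO(\Op)$, and $\Op^{\le n}\subset\Op$ is the scheme of opers with singularity of order at most $n$.

Our conventions on DG categories, t-structures and group actions are those of \cite{RY}, whose results we cite by their numbers in the first arXiv version. All $G((t))$-actions and D-modules are critically twisted. In particular $\gmod$ is the renormalized category, and $\gmod^+$ is the bounded below derived category of smooth modules. A continuous right adjoint of an equivariant functor is automatically equivariant. We often use that a nonzero complex over a finitely generated commutative algebra has a nonzero derived fiber at some geometric point.

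\section{Moy-Prasad and Whittaker preliminaries}

\subsection{Pairs and operations}

A \emph{pair} $(\fk,\phi)$ consists of the Lie algebra of a prounipotent compact open subgroup $K\subset G((t))$ and a continuous character of it. The Kac-Moody extension splits canonically over $\fk$. We set
\[
C(\fk,\phi;M)=\Hom(\on{ind}_{\fk}^{\widehat\fg}\phi,M),
\]
the continuous cohomology of $\fk$ with coefficients in $M\otimes\phi^{-1}$. It does not change when $M$ is replaced by $\Av_*^{K,\phi}M$.

An \emph{operation} is a finite composition of functors of the following kinds:
\begin{itemize}
\item extension of scalars to an algebraically closed field $k'$;
\item translation by an element of $G(k'((t)))$;
\item $\Av_*^{K,\phi}$, for a pair defined over $k'$;
\item $\Av_*^{A,\xi}$, for a torus $A\subset G((t))$ and a character $\xi$ of its Lie algebra.
\end{itemize}
After restricting scalars back to $k$, an operation is convolution with an object $\sK\in D(G((t)))$. It therefore commutes with equivariant functors. It is left t-exact for any compatible t-structure.

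\subsection{Irregular types}\label{ss:types}

Fix an invariant form on $\fg$ that is rational and positive definite on $X_*(T)_\bQ$. Taking constant terms gives a pairing on $\fg((t))$, by which we view elements as functionals.

A \emph{grading} is a $G(F)$-conjugate of a connection $t\partial_t+y$ with $y\in X_*(T)_\bQ$. We denote it by $y$, and its eigenspaces in $\fg((t))$ by $\fg_{y,a}$, $a\in\bQ$. For a graded subspace $E$, we write $E_{y,\ge a}$ and $E_{y,>a}$ for the evident closed spans.

An \emph{irregular type} $(\gamma,y)$ is a grading together with a possibly empty sequence of commuting nonzero semisimple elements $\gamma_i\in\fg_{y,-r_i}$, where $r_1>\dots>r_m>0$. We put $r_0=\infty$, and also write $\gamma$ for $\sum\gamma_i$. Let $\fl^i\subset\fg((t))$ be the centralizer of $\gamma_1,\dots,\gamma_i$. Put $\fl=\fl^m$ and $\fm^i=[\gamma_i,\fl^{i-1}]$, so that $\fl^{i-1}=\fl^i\oplus\fm^i$. Define
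\[
\fh_y=\fl_{y,0},\qquad \fm_y^+=\bigoplus_i\fm^i_{y,>r_i/2},\qquad V_y=\bigoplus_i\fm^i_{y,r_i/2}.
\]
From $[\fl^i,\fm^i]\subset\fm^i$ and $[\fm^i,\fm^i]\subset\fl^{i-1}$ we get
\begin{equation}\label{brackets}
[V_y,V_y]\subset\fl_{y,\ge r_m}+\fm_y^+,\qquad [V_y+\fm_y^+,\fm_y^+]\subset\fl_{y,>r_m}+\fm_y^+ .
\end{equation}
The functional $\gamma$ kills $[\fl,\fg((t))]$ and $[V_y+\fm_y^+,\fm_y^+]$, and $\gamma([-,-])$ is a symplectic form on $V_y$. Hence for $0<s\le r_m$ and $\phi\in\fl_{y,-s}$ we have a pair
\[
[\gamma,y,s,\phi]:=(\fl_{y,\ge s}+\fm_y^+,\ \gamma+\phi).
\]

Trivialize the connection $y$ over $\overline F$, and let $\theta\in G(k)$ be its monodromy, an element of finite order. Then $\gamma_i=X_it^{-r_i}$ with $X_i\in\fg$. The centralizer $L\subset G$ of the $X_i$ is a Levi subgroup normalized by $\theta$, and
\[
\fl_{y,a}=\{Xt^a: X\in\on{Lie}L,\ \theta X=\zeta_aX\}
\]
for roots of unity $\zeta_a$ that are multiplicative in $a$. By \cite{Vi}, the Jordan components of a homogeneous element of $\fl$ are homogeneous, and a homogeneous nilpotent element lies in a homogeneous $\mathfrak{sl}_2$-triple.

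The group $H_y=(L^\theta)^\circ\subset G((t))$ is reductive with Lie algebra $\fh_y$. Choose a maximal torus $A\subset H_y$, and put $\sA=y+X_*(A)_\bQ$. For each $y'\in\sA$, the datum $(\gamma,y')$ is an irregular type and $A$ is a maximal torus of $H_{y'}$. The elements $t^\mu$, $\mu\in X_*(A)$, fix $\gamma$ and act on $\sA$ by translations.

\begin{lemma}\label{conj}
Let $(\gamma',y')$ be an irregular type with the same $r_i$ as $(\gamma,y)$, and suppose the sequences $\gamma'$ and $\gamma$ are conjugate over $\overline F$. Then $(\gamma',y')$ is $G(F)$-conjugate to $(\gamma,y'')$ for some $y''\in\sA$.
\end{lemma}

\begin{proof}
The tuples $(X_i)$ and $(X_i')$ are conjugate over $k$, so we may assume they are equal. Then $\theta'\in L\theta$. Every semisimple element of $L\theta$ is $L$-conjugate to an element of $A\theta$ \cite[1.14]{Lu}. So we may assume $\theta'=a\theta$, with $a\in A$ of finite order. This is the monodromy of some $y''\in\sA$. The ratio of the trivializations of $y'$ and $y''$ is now Galois invariant, and it is the required element of $G(F)$.
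\end{proof}

\subsection{Reductive groups}

Let $H$ be a connected reductive group with maximal torus $A$ and Weyl group $W_H$. Let $U,U'$ be opposite maximal unipotent subgroups normalized by $A$, and let $\psi$ be a nondegenerate character of $\fu'$. Put $Z=Z(U(\fh))$ and $W_\psi=\on{ind}_{\fu'}^{\fh}\psi$.

\begin{theorem}\label{finite}
\begin{enumerate}
\item For an $H$-category $\sC$ with a compatible, compactly generated t-structure, the functors
\[
\Xi=\Av_*^{U',\psi}[\dim U]:\sC^U\to\sC^{U',\psi},\qquad \Av_*^U[\dim U]:\sC^{U',\psi}\to\sC^U
\]
are t-exact.
\item The functor $E\mapsto W_\psi\otimes_ZE$ is a t-exact equivalence from $Z$-modules to $(U',\psi)$-equivariant $\fh$-modules. Under it, $\Xi$ takes a Verma module to its infinitesimal character.
\item We have $C(\fu,W_\psi\otimes_ZE)=\on{Sym}(\fa)\otimes_ZE[-\dim U]$, where $a\in\on{Sym}(\fa)$ acts on the left side by $a+\rho_{\fu}(a)$.
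\item A nonzero complex of $\fh$-modules has nonzero cohomology for the nilradical of some Borel subalgebra defined over an extension of $k$.
\end{enumerate}
\end{theorem}

The exactness of $\Xi$ is the theorem of \cite{BBM}; see \cite[\S2]{Ga} for this form. The second functor in (1) is right adjoint to $\Xi$ and is clearly right t-exact, so it is t-exact. Parts (2) and (3) follow from \cite{Ko}, since Verma modules are free of rank one over $U(\fu')$, and $W_\psi$ is free of rank one over $U(\fa+\fu)$. The complexes in (4) are, up to shift, the fibers of the Beilinson-Bernstein localization, which is conservative.

\subsection{Whittaker invariants}

For $n\ge1$, let $\mathring I_n$ be the subgroup with Lie algebra $\on{Ad}_{t^{-n\check\rho}}(\fn[[t]]+t^n\fg[[t]])$. Let $\psi$ be its character given by the sum of the residues of the simple root coordinates. Following \cite{Ra1}, put $\Whit^{\le n}(\sC)=\sC^{\mathring I_n,\psi}$. This embeds fully faithfully into $\Whit(\sC)$. Let $\Psi$ denote Drinfeld-Sokolov reduction.

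\begin{theorem}[\cite{Ra1}]\label{skryabin}
A shift $\Psi_n$ of $\Psi$ is a t-exact, $\fZ$-linear equivalence from $\Whit^{\le n}(\gmod)^+$ to the category of bounded below ind-coherent sheaves on $\Op$ supported set-theoretically on $\Op^{\le n}$. It sends the module induced from $\psi$ to $\sO_{\Op^{\le n}}$. For $n'\ge n$, the functor $\Av_*:\Whit^{\le n'}\to\Whit^{\le n}$ corresponds, up to shift, to taking sections with support in $\Op^{\le n}$.
\end{theorem}

Here is the precise form of Theorem \ref{B}.

\begin{theorem}\label{generic}
Let $M\in\gmod^+$ be nonzero. There are $n\ge1$ and an operation $\sK$ with values in $\Whit^{\le n}$ such that $\sK\star M\ne0$. If the cohomology of $M$ is supported set-theoretically on $\Op^{\le n_0}$, with $n_0\ge1$, we may take $n=n_0$.
\end{theorem}

We also need the following case of \cite[Lemma 6.1]{RY}. The remaining hypotheses of that lemma concern $(K_{x,r+},\circ)$-invariants, which vanish for a category of depth zero.

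\begin{theorem}[\cite{RY}]\label{criterion}
Let $f$ be an equivariant functor between $G((t))$-categories with compatible t-structures, at least one of which is purely of depth zero. If $f$ is left t-exact on $I_0$-invariants, it is left t-exact.
\end{theorem}

\section{Kac-Moody categories}\label{s:km}

We treat the two parts of Theorem \ref{A} together, with the following notation.
\[
\begin{array}{c|ccccc}
 & P & \sY & S & \bM & d\\\hline
(\Gr) & G[[t]] & \mathbb B\check G & \Op^{\lambda,\mathrm{reg}} & \text{Weyl module of weight }\lambda & 0\\
(\Fl) & I & \check\fn/\check B & \Op^{\lambda,\mathrm{nilp}} & \text{Verma module of weight }w_0\cdot\lambda & \dim\check\fn
\end{array}
\]
We put $Y=G((t))/P$ and $R=\sO(S)$.

\subsection{The category $\gmod_S$}

We recall the geometry of $S$ from \cite[\S2.9]{FG06}. The scheme $\Op^{\lambda,\mathrm{nilp}}$ is the fiber of the residue map $\Op^{\le1}\to\on{Spec}Z(U(\fg))$ over the infinitesimal character of $\lambda$. It is an infinite-dimensional affine space.

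The Deligne extension of the underlying local system gives a $\check G$-torsor on $\Op^{\lambda,\mathrm{nilp}}$ with a nilpotent section of its adjoint bundle. The oper structure lifts these data to a formally smooth map to $\check\fn/\check B$. (If $\lambda+\rho$ is singular, this map lands in the open substack where the simple root coordinates orthogonal to $\lambda+\rho$ are invertible.) For $\lambda$ dominant, $\Op^{\lambda,\mathrm{reg}}$ is the preimage of $0/\check B$.

In both cases we obtain a map $\res:S\to\sY$. We may write $S=S_0\times\mathbb A^\infty$, with $S_0$ affine of finite type, so that $\res$ factors through a smooth map $S_0\to\sY$. The subscheme $S\subset\Op$ is cut out by a regular sequence $x_1,x_2,\ldots\in\fZ$. We choose it so that, for each $n\geq 1$, an initial segment cuts out $S$ in $\Op^{\le n}$ and the remaining terms vanish on $\Op^{\le n}$.

As in \cite[\S3.2]{RY}, define
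\[
\gmod_{S,\nv}=\gmod\overset{\on{IndCoh}^*(\Op)}{\otimes}\on{IndCoh}^*(S).
\]
This is the category of $R$-modules in the corresponding category for $\Op^{\le1}$, which is studied in \cite[\S6]{Ra2}. It has a $G((t))$-action and a t-structure. Its heart consists of the smooth modules on which $\fZ$ acts through $R$. There are continuous equivariant adjoint functors
\[
i_*:\gmod_{S,\nv}\rightleftarrows\gmod:i^!,
\]
with $i_*$ t-exact and conservative. By construction, for a module $M$ the object $i_*i^!M$ is the Koszul complex of the $x_j$ acting on $M$.

Let $\gmod_S^c\subset\gmod_{S,\nv}$ consist of the objects whose image under $i_*$ is compact. Let $\gmod_S$ be its ind-completion, with the t-structure generated by connective compact objects.

\begin{lemma}\label{cobar}
\begin{enumerate}
\item If $M\in\gmod_{S,\nv}^{\ge0}$, the cone of $M\to i^!i_*M$ also lies in degrees $\ge0$.
\item The category $\gmod_{S,\nv}^+$ is the bounded below derived category of its heart.
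\end{enumerate}
\end{lemma}

\begin{proof}
The map in (1) becomes split injective after applying $i_*$, and $i^!$ is left t-exact.

For (2), let $J$ be an injective smooth module. The module induced from $t^n\fg[[t]]$ is flat over $\sO(\Op^{\le n})$ by \cite{EF}. So the invariants of $t^n\fg[[t]]$ in $J$ are injective over $\sO(\Op^{\le n})$. Taking the union over $n$, the Koszul complex of $J$ has no higher cohomology, so $i^!J$ lies in the heart. Every object of the heart embeds in some $i^!J$, and has no higher Ext groups to any $i^!J$ by adjunction. This implies (2).
\end{proof}

\subsection{The functor $\Gamma$}

We use three known facts. The references to Frenkel and Gaitsgory treat simple $\fg$; the statements pass to products and are elementary for tori.

\smallskip
(a) The center acts on $\bM$ through $R$, and $\on{End}(\bM)=R$ in the abelian category of modules \cite{FGw}, \cite[\S13]{FG06}.

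\smallskip
(b) There is a monoidal functor $\sZ:\QCoh(\sY)\to D(P\backslash G((t))/P)$. If $\Delta$ is the basic Iwahori-Whittaker sheaf on $Y$, then $\Delta\star\sZ(-)$ is an equivalence $\QCoh(\sY)\simeq\Whit^{\le1}(D(Y))$. In case $(\Gr)$, $\sZ$ is the Satake functor and the equivalence is t-exact \cite{ABBGM}.

In case $(\Fl)$ this is \cite{AB}; see \cite{FGfl} for the DG enhancement. For $V\in\Rep(\check G)$, the functor $\sZ$ sends $V\otimes\sO$ to the central sheaf, and its tautological endomorphism to the logarithm of monodromy. For $\mu$ dominant, it sends $\sO(\mu)$ to the costandard sheaf $j_{t^\mu,*}$. For all $V$ and $\mu$, both $\sZ(V\otimes\sO(\mu))$ and its convolution with $\Delta$ are perverse.

\smallskip
(c) There are isomorphisms $\sZ(V\otimes\sO)\star\bM\simeq\res^*(V\otimes\sO)\otimes_R\bM$, compatible with tensor products. In case $(\Fl)$ they match the logarithm of monodromy with the residue. This is the main theorem of \cite{FGfus} for adjoint $G$. In case $(\Gr)$ for reductive $G$, it is contained in the compatibility of the fundamental local equivalence with geometric Satake \cite{GLC2}.

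\begin{lemma}\label{W}
The object $\bW=\Delta\star\bM$ lies in the heart, and $\Psi_1(\bW)\simeq R$ as a $\fZ$-module.
\end{lemma}

\begin{proof}
In case $(\Gr)$ we have $\Psi_1(\Delta\star\bM)=\Psi(\bM)$ by \cite{Ra1}, and $\Psi(\bM)=R$ by \cite{FGw}.

In case $(\Fl)$, convolution with $\Delta$ is, up to translation, the functor $\Xi$ for $G$. It commutes with induction from $\fg[[t]]$. By Theorem \ref{finite}(2), $\bW$ is thus the derived fiber, at the infinitesimal character of $\lambda$, of the module induced from $\psi$. The algebra $Z(U(\fg))$ acts on that module through the residue map \cite[\S7]{FG06}. Now apply Theorem \ref{skryabin}.
\end{proof}

\begin{proposition}\label{functor}
The functor $\QCoh(S)\to\gmod_{S,\nv}^P$, $Q\mapsto Q\otimes_R\bM$, is naturally $\QCoh(\sY)$-linear.
\end{proposition}

\begin{proof}
Let $\mathsf P\subset\QCoh(\sY)^\heartsuit$ be the additive monoidal subcategory spanned by the $V\otimes\sO(\mu)$, with $\mu=0$ in case $(\Gr)$. By (a), our functor embeds the category $\mathsf V$ of vector bundles on $S$ fully faithfully into the heart.

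It suffices to show that $\mathsf P$ preserves $\mathsf V$ and acts on it through $\res^*$. Indeed, this is a statement about ordinary categories, and it yields $\mathsf P$-linearity on $\QCoh(S)$, which is freely generated by $\mathsf V$. Linearity over $\QCoh(\sY)$ follows, because $\QCoh(\sY)$ is a monoidal localization of the DG category freely generated by $\mathsf P$. In case $(\Gr)$, we are now done by (c).

Consider case $(\Fl)$, and write $\bM_\nu$ for the Verma module of highest weight $\nu$. Let $\sigma$ be a simple affine reflection whose root has classical part $\alpha$. The $\mathfrak{sl}_2$ calculation gives $j_{\sigma,*}\star\bM_\nu\simeq\bM_{s_\alpha\cdot\nu}$ whenever $\langle\nu+\rho,\check\alpha\rangle\ge0$. For $\mu$ dominant, the positive affine roots made negative by $t^\mu$ have negative classical parts. Since $w_0\cdot\lambda+\rho$ is antidominant, the formula applies at each step of a reduced word for $t^\mu$. At critical level translations act trivially on weights, so $j_{t^\mu,*}\star\bM\simeq\bM$.

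Together with (c), this shows that $\mathsf P$ acts on $\mathsf V$ through a monoidal functor $\varepsilon:\mathsf P\to\mathsf V$. It agrees with $\res^*$ on $\Rep(\check G)$ and on the tautological endomorphisms. By Lemma \ref{W}, it preserves bounded acyclic complexes.

Let $b_\mu:V^\mu\otimes\sO\to\sO(\mu)$ be the tautological surjection, for $\mu$ dominant. Its Koszul complex is acyclic, so $\varepsilon(b_\mu)$ is surjective. The maps $\varepsilon(b_\mu)$ satisfy the Pl\"ucker relations and kill the image of the residue. They therefore define a $\check B$-reduction whose nilradical contains the residue. On the dense open subset of $S$ where the residue is regular, there is only one such reduction. Hence ours is the one given by $\res$.

We obtain isomorphisms $\varepsilon(V\otimes\sO(\mu))\simeq\res^*(V\otimes\sO(\mu))$ that are compatible with tensor products, with $\Rep(\check G)$, with the tautological endomorphisms and with the $b_\mu$. By Serre vanishing on $\check\fg\times\check G/\check B$, these data generate all maps $V\otimes\sO\to V'\otimes\sO(\mu)$ for $\mu$ sufficiently dominant. Naturality for any other map can be checked after twisting by a line bundle and precomposing with a surjection $\on{id}\otimes b_\mu$. So $\varepsilon\simeq\res^*$.
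\end{proof}

Put $\sB=D(Y)\otimes_{\QCoh(\sY)}\QCoh(S)$. Proposition \ref{functor} gives an equivariant functor
\[
\Gamma:\sB\to\gmod_{S,\nv},\qquad \sF\boxtimes Q\mapsto\sF\star(Q\otimes_R\bM).
\]
Put also $\sB'=D(Y)\otimes\QCoh(\mathbb A^\infty)$. The smooth affine map $q:S\to\sY\times\mathbb A^\infty$ gives equivariant adjoint functors
\[
q^*:\sB'\rightleftarrows\sB:q_*,
\]
with $q_*$ conservative. In particular, $\sB$ is compactly generated by the image of $q^*$. Both categories are purely of depth zero, by \cite[Lemma 4.4]{RY} and the proof of \cite[Theorem 4.5]{RY}.

The category $\sB'$ has the product t-structure, and its compact objects are bounded and stable under truncation. We let $\sB^+$ consist of the objects $\sG$ with $q_*\sG$ bounded below. In case $(\Gr)$ we give $\sB$ the t-structure generated by $q^*(\sB'^{\le0})$, as in \cite{RY}. Then $q_*$ is t-exact, because convolution with Satake sheaves is.

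Since $Y$ is ind-proper and $\bM$ is compact, $i_*\Gamma$ preserves compact objects; see the proof of \cite[Corollary 3.7]{RY}. So $\Gamma$ sends $\sB^c$ to $\gmod_S^c$. The functor in Theorem \ref{A} is the ind-extension of this restriction.

\subsection{Localization theorem}

Theorem \ref{A} is contained in the following statement.

\begin{theorem}\label{main}
The functor $\Gamma$ restricts to equivalences
\[
\sB^+\simeq\gmod_{S,\nv}^+\qquad\text{and}\qquad\sB^c\simeq\gmod^c_S.
\]
In case $(\Gr)$, both $\Gamma$ and the resulting equivalence $\sB\simeq\gmod_S$ are t-exact.
\end{theorem}

In Section \ref{s:generation} we deduce this from Theorem \ref{generic} and the next two lemmas.

\begin{lemma}\label{whitlemma}
The functor $\Gamma$ restricts to an equivalence between the $(\mathring I_1,\psi)$-equivariant objects of $\sB^+$ and those of $\gmod_{S,\nv}^+$.
\end{lemma}

\begin{lemma}\label{amplitude}
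The functor $\Gamma q^*$ has cohomological amplitude in $[0,d]$.
\end{lemma}

\begin{corollary}
Let $\chi$ be an oper whose underlying $\check G$-local system is trivial. The abelian category of smooth critical level modules with central character $\chi$ is equivalent to the heart of $D_{\crit}(\Gr_G)\otimes_{\Rep(\check G)}\on{Vect}$. In particular, it does not depend on $\chi$.
\end{corollary}

\begin{proof}
The point $\chi$ lies in some $\Op^{\lambda,\mathrm{reg}}$. In the two hearts identified by Theorem \ref{main}, pass to the objects killed by its maximal ideal.
\end{proof}

\begin{remark}
In \cite{FGfl} the group is simply connected, and the functor is shown to be fully faithful. The conjecture there then asserts that global sections of coherent D-modules generate $\gmod^c_S$ under finite colimits and retracts. Theorem \ref{main} gives this for the adjoint group. The neutral component of $\Fl_G$ suffices, because the sheaves $\sZ(\sO(\mu))$ fix $\bM$ and permute the components transitively.
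\end{remark}

\section{Invariant subcategories}

This section proves Lemma \ref{whitlemma}.

\begin{lemma}\label{ab}
The functor $\sZ$ has bounded amplitude. The equivalence $\Whit^{\le1}(D(Y))\to\QCoh(\sY)$ has amplitude in $[0,d]$.
\end{lemma}

\begin{proof}
Only case $(\Fl)$ needs an argument. A quasi-coherent sheaf on $\check\fn/\check B$ has a Koszul resolution of length $d$ by sheaves $E\otimes\sO$ with $E\in\Rep(\check B)^\heartsuit$. Each of these is a union of iterated extensions of line bundles, so $\sZ$ sends it to the heart.

For the second claim, let $\sG\in\on{Perf}(\sY)$ correspond to a perverse sheaf. As the $\sO(\mu)$ also correspond to perverse sheaves, $\Hom(\sO(\mu),\sG)$ and $\Hom(\sG,\sO(\mu))$ lie in degrees $\ge0$. Every nonzero sheaf on $\sY$ receives a nonzero map from some $\sO(\mu)$, so $\sG$ and $\sG^\vee$ lie in degrees $\ge0$. Since $\check\fn$ is smooth of dimension $d$, the complex $\sG=(\sG^\vee)^\vee$ lies in degrees $\le d$.
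\end{proof}

\begin{proof}[Proof of Lemma \ref{whitlemma}]
By (b), $\Whit^{\le1}(\sB)=\QCoh(S)$. By Lemma \ref{ab}, its intersection with $\sB^+$ is $\QCoh(S)^+$. On this category $\Gamma$ is $Q\mapsto Q\otimes_R\bW$.

Every $R$-module is a filtered colimit of perfect ones. So Lemma \ref{W} and Theorem \ref{skryabin} show that $Q\mapsto Q\otimes_R\bW$ is t-exact and is an equivalence on hearts. It remains to show that $\on{Ext}^{>0}(\bW,M)=0$ in $\gmod_{S,\nv}$, for $M$ in the heart of the Whittaker category.

Embed $\Psi_1(i_*M)$ in a discrete $\fZ$-module that is coinduced from an injective $\sO(\Op^{\le1})$-module and supported on $\Op^{\le 1}$. This module has no higher Koszul cohomology for the $x_j$. Let $J$ be the Whittaker module corresponding to it. Then $i^!J$ lies in the heart and contains $M$, and
\[
\on{Ext}^{>0}(\bW,i^!J)=\on{Ext}^{>0}(i_*\bW,J)=0
\]
by Theorem \ref{skryabin}. As $\bW$ is projective in the heart, the claim follows by dimension shifting.
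\end{proof}

\section{Genericity}\label{s:generic}

Fix a nonzero $M\in\gmod^+$. We say that a pair $(\fk,\phi)$ \emph{occurs} if $C(\fk,\phi;M')\ne0$ for some $M'$ obtained from $M$ by an operation. This notion is invariant under conjugation. We enlarge the ground field whenever needed, without comment.

\subsection{Reduction step}

\begin{lemma}\label{moves}
Let $\fk\subset\fk'$ be Lie algebras of prounipotent compact open subgroups.
\begin{enumerate}
\item If $(\fk',\phi)$ occurs, so does $(\fk,\phi)$.
\item Suppose $(\fk,\phi)$ occurs, $[\fk',\fk']\subset\fk$, and $\phi([\fk',\fk'])=0$. Then $(\fk',\phi')$ occurs for some extension $\phi'$ of $\phi$.
\item In the setting of \emph{(2)}, let $E$ be a subspace of some $\fg_{y,>0}$. Suppose that $[E,\fk']\subset\fk$, that $\phi([E,\fk])=0$, and that $x\mapsto\phi([x,-])$ maps $E$ onto $(\fk'/\fk)^*$. Then every extension of $\phi$ to $\fk'$ occurs.
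\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Hochschild-Serre spectral sequence, since $\fk$ is subnormal in $\fk'$. In (2), $C(\fk,\phi;M')$ is a complex of sheaves on the affine space of extensions of $\phi$. Its fiber at $\phi'$ is a shift of $C(\fk',\phi';M')$, and some fiber is nonzero. In (3), $\exp(x)$ normalizes $\fk'$ and translates this affine space by $\pm\phi([x,-])$.
\end{proof}

\begin{lemma}\label{perturb}
Suppose $[\gamma,y,s,\phi]$ occurs, with $0<s<r_m$. Let $\beta$ be a rational cocharacter of $H_y$ and $c\in\bQ$. For small $\epsilon>0$, put $y'=y+\epsilon\beta$ and $s'=s+\epsilon c$. Then $(\fl_{y',\ge s'}+\fm_{y'}^+,\gamma+\phi)$ occurs.
\end{lemma}

\begin{proof}
We have $\fl_{y',\ge s'}\subset\fl_{y,\ge s}$ and $\fm_{y'}^+=\fm_y^++V_y^{\beta>0}$, where $V_y^{\beta>0}$ is isotropic. By \eqref{brackets}, Lemma \ref{moves}(3) with $E=V_y$ allows us to adjoin $V_y^{\beta>0}$ to the given pair. Then apply Lemma \ref{moves}(1).
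\end{proof}

\begin{proposition}\label{exhaustion}
There is an irregular type $(\gamma,y)$ such that $(\fl_{y,>0}+\fm_y^+,\gamma)$ occurs.
\end{proposition}

\begin{proof}
Call $(\gamma,y,s)$ \emph{admissible} if $0\le s<r_m$ and $(\fl_{y,>s}+\fm_y^+,\gamma)$ occurs. The lowest cohomology of $M$ is a smooth module, so $(\emptyset,0,s)$ is admissible for large $s$.

Given an admissible triple, minimize $s$ as $y$ varies in $\sA$. The minimum is attained. Indeed, the lattice depends only on the face containing $(y,s)$ in a locally finite rational hyperplane arrangement that is periodic under $X_*(A)$. It can only shrink when we pass to the boundary of a face, so Lemma \ref{moves}(1) applies. If the minimum is $0$, we are done.

Otherwise, by Lemma \ref{moves}(2), some $[\gamma,y,s,\phi]$ occurs. Let $\phi=\phi_{ss}+\phi_n$ be the Jordan decomposition. An $\mathfrak{sl}_2$-triple for $\phi_n$ in the centralizer of $\phi_{ss}$ gives a cocharacter $\beta$ of $H_y$ that fixes $\phi_{ss}$ and has weight $2$ on $\phi_n$. After conjugating, $\beta$ lands in $A$. For $y'=y+\epsilon\beta$, the functional $\phi_n$ vanishes on $\fl_{y',\ge s}$. So $[\gamma,y',s,\phi_{ss}]$ occurs, by Lemma \ref{perturb}. Minimality of $s$ forces $\phi_{ss}\ne0$.

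Let $\gamma'$ be the sequence $\gamma$ followed by $\phi_{ss}$, and let $\fl=\fl'\oplus\fm'$ be the corresponding decomposition. For $s/2<u\le s$, put
\[
\fk_u=\fl'_{y',\ge s}+\fm'_{y',\ge u}+\fm^+_{y'}.
\]
We know that $(\fk_s,\gamma')$ occurs. We decrease $u$, applying Lemma \ref{moves}(3) at each jump with $E=\fm'_{y',s-u}$. The hypotheses hold because $[E,\fk_u]\subset\fk_s$, and because $\phi_{ss}([-,-])$ pairs $E$ perfectly with $\fm'_{y',u}$ and trivially with the other summands of $\fk_u$. Thus $(\gamma',y',s')$ is admissible for $s'$ slightly less than $s$.

We now repeat the argument. At each step either $\dim_F\fl$ drops, or $\phi_{ss}$ is central in $\fl$. The degrees appearing in the center of $\fl$ form a discrete set that does not depend on $y\in\sA$. As $s$ strictly decreases, the process terminates.
\end{proof}

\subsection{Depth zero}

Fix $(\gamma,y_0)$ as in Proposition \ref{exhaustion}. After conjugating, we may assume $y_0\in X_*(T)_\bQ$ and $A\subset T$. For $y\in\sA$, put $\fj_y=\fl_{y,>0}+\fm_y^+$.

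\begin{proposition}\label{depthzero}
Let $y\in\sA$. Let $\fu$ be the nilradical of a Borel subalgebra of $\fh_y$, let $\psi$ be a nondegenerate character of $\fu$, and let $\Lambda\subset V_y$ be a $\fu$-stable Lagrangian. Then $(\fj_y+\fu+\Lambda,\gamma+\psi)$ occurs.
\end{proposition}

The subalgebra $\fj_y$ is an ideal in $\mathfrak p_y=\fh_y+V_y+\fj_y$, and $\gamma$ is an invariant character of it. So
\[
\mathsf N_y(M')=C(\fj_y,\gamma;M')
\]
is a complex of modules over $\mathcal U_y$, the quotient of the critical level enveloping algebra of $\mathfrak p_y$ by the relations $x=\gamma(x)$, $x\in\fj_y$. Let $\mathcal W_y$ be the Weyl algebra of $V_y$. Let $\omega:\fh_y\to\mathcal W_y$ be the usual map to symmetrized quadratic elements.

For an $A$-stable lattice $\fk$, define $\rho(\fk)\in\fa^*$ by
\[
2\rho(\fk)=\on{tr}(-\mid\fk/\fk')-\on{tr}(-\mid\fg[[t]]/\fk'),
\]
where $\fk'$ is any small $A$-stable lattice. The next lemma is the only place in this section's argument where the level matters.

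\begin{lemma}\label{critical}
There is an isomorphism $\mathcal U_y\simeq U(\fh_y)\otimes\mathcal W_y$ under which $a\otimes1$, for $a\in\fa$, corresponds to $a+\rho(\fj_y)(a)-\omega(a)$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the constant term of the Killing form. The critical cocycle is $-\frac12\kappa(t\partial_tX,X')$. On $\fg_{y,0}$ we have $t\partial_tX=-[y,X]$, so there the cocycle equals $\frac12\kappa(y,[X,X'])$. Hence $X\mapsto X+\frac12\kappa(y,X)$ splits the extension over $\fh_y$. Subtracting $\omega(X)$ gives a copy of $\fh_y$ commuting with $\mathcal W_y$, and so a tensor decomposition by the PBW theorem.

It remains to see that $2\rho(\fj_y)-\kappa(y,-)$ extends to a character of $\fh_y$. Summing over the roots of $\fg$, we find
\[
2\rho(\fg_{y,>0})=\sum_\alpha\lceil\alpha(y)\rceil\,\alpha=\kappa(y,-)+\sum_{0\le c<1}c\cdot\on{tr}(-\mid\fg_{y,-c}).
\]
Each trace in the last sum is a character of $\fh_y$. So is the trace on $\fg_{y,>0}/\fj_y$.
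\end{proof}

From now on $\fh_y$ acts on $\mathsf N_y(M')$ through the first tensor factor. Let $\fu$ and $\Lambda$ be as in the proposition, let $\psi$ be any character of $\fu$, and let $\sF_\Lambda=\mathcal W_y/\mathcal W_y\Lambda$ be the Fock module. Since $\omega(\fu)\subset\mathcal W_y\Lambda$, we have
\begin{equation}\label{decouple}
C(\fj_y+\fu+\Lambda,\gamma+\psi;M')=\Hom_{\mathcal U_y}\big(\on{ind}_\fu^{\fh_y}\psi\boxtimes\sF_\Lambda,\ \mathsf N_y(M')\big).
\end{equation}
This has three consequences.
\begin{itemize}
\item[(i)] If $C(\fu,\psi;\mathsf N_y(M'))\ne0$, then $(\fj_y+\fu+\Lambda,\gamma+\psi)$ occurs. Indeed, this complex of $\mathcal W_y$-modules has a nonzero fiber at some character of $\Lambda$. Translation by $\exp(V_y)$ fixes the first tensor factor and moves that character to $0$.
\item[(ii)] The functor $\mathsf N_y$ intertwines averaging for this pair with $\Av_*^{U,\psi}\boxtimes\Av_*^\Lambda$. Indeed, $\mathsf N_y$ is equivariant for the group with Lie algebra $\mathfrak p_y$, and averaging on $\mathcal U_y$-modules is the projection onto the subcategory generated by the first argument in \eqref{decouple}.
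\item[(iii)] Suppose $\psi=0$ and $\fk=\fj_y+\fu+\Lambda$ is $A$-stable. For $a\in\fa$, the operator $a+\rho(\fk)(a)$ on the left of \eqref{decouple} corresponds to $a\otimes1+\rho_\fu(a)$ on the right. This follows from Lemma \ref{critical}, as $\omega(a)\equiv-\frac12\on{tr}(a\mid\Lambda)$ modulo $\mathcal W_y\Lambda$.
\end{itemize}
We also recall that the cohomology of any Lagrangian with coefficients in any Fock module is one-dimensional.

The subspace $V_y^A$ does not depend on $y\in\sA$. Fix a Lagrangian $\Lambda^0$ in it. Call $y$ \emph{general} if $\fh_y=\fa$ and $V_y=V_y^A$, and in that case put $\fk_y=\fj_y+\Lambda^0$. Say that $\nu\in\fa^*$ is \emph{attained} at a general point $y$ if, for some $M'$ obtained from $M$ by an operation, the lowest nonzero cohomology of $C(\fk_y,\gamma;M')$ contains an $\fa$-eigenvector of weight $\nu-\rho(\fk_y)$.

Call $v\in X_*(A)_\bQ$ \emph{general} if no nonzero weight of $A$ in $\fg$ vanishes on it. Given such a $v$ and any $y\in\sA$, the points $y^\pm=y\pm\epsilon v$ are general, and
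\[
\fk_{y^\pm}=\fj_y+\fu^\pm+\Lambda^\pm,\qquad \fu^\pm=\fh_y^{\pm v>0},\qquad \Lambda^\pm=V_y^{\pm v>0}+\Lambda^0.
\]

\begin{lemma}\label{wall}
Suppose $\nu$ is attained at $y^-$, and $\nu(\check\beta)\notin\mathbb Z_{>0}$ for every root $\beta$ of $\fu^-$. Then Proposition \ref{depthzero} holds at $y$, and $\nu$ is attained at $y^+$.
\end{lemma}

\begin{proof}
Let $M'$ attain $\nu$ at $y^-$. By averaging, we may assume it is equivariant for the pair $(\fk_{y^-},\gamma)$. Then $\mathsf N_y(M')=X\boxtimes\sF_{\Lambda^-}$ by Kashiwara's lemma, with $X$ a bounded below $U^-$-equivariant complex of $\fh_y$-modules. By (iii), the lowest cohomology of $X$ contains a $\fu^-$-invariant vector of weight $\nu-\rho_{\fu^-}$. The Verma module with this highest weight is simple by hypothesis, so it embeds in that cohomology.

Let $\psi$ be any nondegenerate character of $\fu^+$. Let $M''$ be the average of $M'$ for the pair $(\fk_{y^+},\gamma+\psi)$. By (ii), $\mathsf N_y(M'')$ is a shift of $\Xi X\boxtimes\sF_{\Lambda^+}$. By Theorem \ref{finite}(1) and (2), we have $\Xi X=W_\psi\otimes_ZE$, where the lowest cohomology of $E$ contains the character $k_\nu$ of $Z$. In particular $E\ne0$. As all Borel subalgebras of $\fh_y$ are conjugate, (i) gives the first claim.

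Now translate $M''$ by a lift of the longest element of $W_{H_y}$. By Theorem \ref{finite}(3) and (iii), the $(\fk_{y^+},\gamma)$-cohomology of the result is a shift of $\on{Sym}(\fa)\otimes_ZE$, where $a\in\on{Sym}(\fa)$ acts as $a+\rho(\fk_{y^+})(a)$. Since $\on{Sym}(\fa)$ is free over $Z$, its lowest cohomology contains $\on{Sym}(\fa)\otimes_Zk_\nu$. This has an eigenvector of weight $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{depthzero}]
We have $\mathsf N_{y_0}(M')\ne0$ for some $M'$. By Theorem \ref{finite}(4) and (i), $(\fk_{y_1},\gamma)$ occurs for a general point $y_1$ near $y_0$. For $\xi\in\fa^*$ we have
\[
C(\fk_{y_1},\gamma;\Av_*^{A,\xi}M')=\bigoplus_{\xi'\in\xi+X^*(A)}\Hom_\fa\big(k_{\xi'},C(\fk_{y_1},\gamma;M')\big),
\]
with $\fa$ acting on each summand through $\xi'$. This is nonzero for suitable $M'$ and $\xi$. So some $\nu$ is attained at $y_1$.

Choose a $\bQ$-linear retraction $\on{Re}$ from the ground field to $\bQ$. Let $v_0\in X_*(A)_\bQ$ be dual to $\on{Re}\circ\,\nu$ under the invariant form. For a root $\beta$ of any $\fh_y$, the numbers $\beta(v_0)$ and $\on{Re}\nu(\check\beta)$ have the same sign. Let $\Sigma$ be a chamber of general vectors whose closure contains $v_0$. For $v\in\Sigma$ we get
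\[
\beta(v)<0\ \Longrightarrow\ \beta(v_0)\le0\ \Longrightarrow\ \nu(\check\beta)\notin\mathbb Z_{>0}.
\]
So the numerical hypothesis of Lemma \ref{wall} holds at every point of the ray $y_1+\bQ_{>0}v$.

A bounded segment of this ray contains finitely many points that are not general, and $\fk_y$ is constant between them. By induction, the proposition holds at every point of the ray, hence on all of $y_1+\Sigma$. Every point of $\sA$ has an $X_*(A)$-translate in this cone.
\end{proof}

When $\gamma$ is empty, the same argument gives a sharper result.

\begin{lemma}\label{detect}
Let $M$ be an $I_0$-equivariant module containing a highest weight vector. There is a convolution functor $\Phi:\sC^{I_0}\to\Whit^{\le1}(\sC)$ with $\Phi(M)\ne0$, which is t-exact for every $\sC$ with a compatible, compactly generated t-structure.
\end{lemma}

\begin{proof}
Run the walk above with $\gamma$ empty, from a point of the fundamental alcove to a translate of $\check\rho$. A weight is attained at the start by $M$ itself, and all $V_y$ vanish. At each wall we apply $\Xi$ for $H_y$, then a translation, and then $\Av_*^{U^+}$. At the endpoint we apply $\Xi$ and a translation carrying the resulting pair to $(\on{Lie}\mathring I_1,\psi)$. Each of these functors is t-exact up to shift, by Theorem \ref{finite}(1).
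\end{proof}

\subsection{Positive depth}

Put $r_{m+1}=0$. For $0\le i\le m$, an \emph{$i$-th truncation} is an irregular type $(\delta,y)$ with depths $r_1,\dots,r_i$ such that $\delta$ is conjugate over $\overline F$ to $(\gamma_1,\dots,\gamma_i)$. In the next proposition, $\fl$, $\fm^+$, $\fh$ and $V$ are those attached to $\delta$.

\begin{proposition}\label{positive}
Let $(\delta,y)$ be an $i$-th truncation, and let $r_{i+1}<s\le r_i$. If $f\in\fl_{y,-s}$ is regular nilpotent in $\fl$, then $[\delta,y,s,f]$ occurs.
\end{proposition}

\begin{proof}
We use descending induction on $i$. Put $r=r_{i+1}$. Choose a homogeneous $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fl$. In this proof, parenthesized superscripts denote eigenvalues of $h/2$; on $\fl$ these are integers. For $r\le u\le s$, let
\[
y(u)=y+(u-s)h/2,
\]
so that $f$ has degree $-u$ for $y(u)$. We show that $\pi_u=[\delta,y(u),u,f]$ occurs for all $r<u\le s$.

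\emph{The start, when $i=m$.} By Lemma \ref{conj}, we may assume $\delta=\gamma$ and $y(0)\in\sA$. The centralizer of $h$ in $\fl$ is abelian. So $\fu=\fh_{y(0)}^{(>0)}$ is the nilradical of a Borel subalgebra, and $f$ is a regular nilpotent element of $\fh_{y(0)}$, defining a nondegenerate character of $\fu$. For small $u>0$, the lattice of $\pi_u$ is $\fj_{y(0)}+\fu+V_{y(0)}^{(>0)}$. Adding a Lagrangian of $V_{y(0)}^{(0)}$ gives a pair as in Proposition \ref{depthzero}. So $\pi_u$ occurs.

\emph{The start, when $i<m$.} By Lemma \ref{conj}, we may assume $\delta=(\gamma_1,\dots,\gamma_i)$. Use the description of Section \ref{ss:types} for $(\delta,y(r))$. The automorphism $\zeta_{-r}^{-1}\theta$ of $\on{Lie}L$ preserves the Kostant slice of our triple. Its action on the adjoint quotient depends only on the coset $L\theta$, so it fixes the class of $X_{i+1}$. Hence it fixes the unique point of the slice in that class.

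We thus obtain a regular element $\phi\in\fl_{y(r),-r}$, with $\phi-f\in\fl^{(\ge0)}$, whose semisimple part $\phi_{ss}$ is conjugate to $\gamma_{i+1}$ over $\overline F$ in the centralizer of $\delta$. Then $((\delta,\phi_{ss}),y(r))$ is an $(i+1)$-th truncation, and $\phi_n$ is regular nilpotent in its centralizer. By induction and Lemma \ref{moves}(1), $[\delta,y(r),r,\phi]$ occurs. For $u$ slightly larger than $r$, the functional $\phi-f$ vanishes on $\fl_{y(u),\ge u}$. So $\pi_u$ occurs, by Lemma \ref{perturb}.

\emph{Propagation.} The pair $\pi_u$ is locally constant outside a finite set of $u$. If $\pi_u$ occurs and $u<s$, then $\pi_{u+\epsilon}$ occurs by Lemma \ref{perturb}. Suppose instead that $\pi_{u-\epsilon}$ occurs. Its lattice contains
\[
\fl_{y(u),>u}+\fl_{y(u),u}^{(\le1)}+\fm_{y(u)}^+ .
\]
By Lemma \ref{moves}(1) and (2), $[\delta,y(u),u,f+x]$ occurs for some $x\in\fl_{y(u),-u}^{(\le-2)}$. The map
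\[
\on{ad}f:\fh_{y(u)}^{(b)}\to\fl_{y(u),-u}^{(b-1)}
\]
is onto for $b\le0$. So $f+x$ is conjugate to $f$ under $\exp(\fh_{y(u)}^{(<0)})$, and $\pi_u$ occurs.
\end{proof}

\subsection{Proof of Theorems \ref{generic} and \ref{B}}

\begin{proof}
Take any $n>r_1+1$ and a small rational $\epsilon>0$. Put $y=(n+\epsilon)\check\rho$ and $s=n-1+\epsilon$. Let $f\in t\fg$ be the regular nilpotent element representing the character $\psi$; it has degree $-s$. By Proposition \ref{positive} with $i=0$, the pair $(\fg_{y,\ge s},f)$ occurs.

For $0<u\le s$, let $\fk_u=\fg_{y,\ge s}+\fn((t))_{y,\ge u}$. We decrease $u$ and apply Lemma \ref{moves}(3) at each jump, with $E=\fb^-((t))_{y,s-u}$. This is allowed because $[E,\fk_u]\subset\fg_{y,\ge s}$, and $\on{ad}f$ maps $E$ onto $\fn^-((t))_{y,-u}$. We conclude that $(\fg_{y,\ge s}+\fn((t))_{y,>0},f)$ occurs. This pair is $(\on{Lie}\mathring I_n,\psi)$, which proves the first assertion of Theorem \ref{generic}.

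Operations preserve set-theoretic support over $\Op$. So the second assertion follows from the last sentence of Theorem \ref{skryabin}.

Finally, suppose $M$ is a finitely generated module and $\Psi(gM_{k'})=0$ for all $k'$ and $g$. Then $M$ is equivariant for a congruence subgroup. We claim that both properties are preserved by operations. Each average of such an object is taken over a finite-dimensional affine group $H$, so it is a finite iterated extension of shifts of the family of translates $\sO(H)\otimes M$. The reduction of any translate of this family is a complex of $\sO(H)$-modules with zero fibers, so it vanishes. This proves the claim. Hence $\Psi(\sK\star M)=0$ for every operation $\sK$, contradicting Theorems \ref{generic} and \ref{skryabin}.
\end{proof}

\begin{corollary}\label{irred}
Let $\chi\in\Op^{\le n}(k)$, with $n\ge1$, and let $M$ be a nonzero module with central character $\chi$. Then the simple module $\Psi_n^{-1}(k_\chi)$ is a direct summand of a cohomology module of some convolution of $M$.
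\end{corollary}

\begin{proof}
The cohomology of the object $\sK\star M$ of Theorem \ref{generic} is killed by the maximal ideal of $\chi$. Apply Theorem \ref{skryabin}.
\end{proof}

\section{Exactness}

\subsection{Reduction step}

\begin{lemma}\label{transfer}
Let $\sC$ be a $G((t))$-category with a compatible, compactly generated t-structure, and let $f:\sC\to\gmod_{S,\nv}$ be equivariant. Suppose $f$ has amplitude in $[0,d]$ on $\Whit^{\le1}(\sC)$, and let $c\in\sC^{I_0}$. If $c\in\sC^{\le0}$, then $H^j(fc)=0$ for $j>d$. If $c\in\sC^{\ge0}$, then $H^j(fc)=0$ for $j<0$.
\end{lemma}

\begin{proof}
Suppose $M=H^j(fc)$ is nonzero. It is $I_0$-equivariant, so it has nonzero $I_0$-invariant vectors. The residue is constant on $S$, so $Z(U(\fg))$ acts on these vectors by a character. Thus $\mathfrak t$ acts on them locally finitely, and $M$ contains a highest weight vector. With $\Phi$ as in Lemma \ref{detect}, we get $H^j(f\Phi c)=\Phi(M)\ne0$. The claims follow, since $\Phi$ is t-exact on $\sC$.
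\end{proof}

\subsection{Proof of Lemma \ref{amplitude}}

\begin{proof}
It suffices to treat $f=i_*\Gamma q^*$. On $\Whit^{\le1}(\sB')=\QCoh(\sY\times\mathbb A^\infty)$, it is given by $\sG\mapsto q^*\sG\otimes_R\bW$. As $q$ is flat, Lemma \ref{ab} shows that it has amplitude in $[0,d]$ there. So Lemma \ref{transfer} applies.

Every object of $(\sB'^{I_0})^{\ge0}$ is a filtered colimit of compact objects in degrees $\ge0$, and $f$ sends these to bounded objects. Hence $f$ is left t-exact on $I_0$-invariants. By Theorem \ref{criterion}, it is left t-exact.

Since $f$ preserves compact objects, its right adjoint $f^R$ is continuous and equivariant. By Lemma \ref{transfer}, $f[d]$ is right t-exact on $I_0$-invariants, so $f^R[-d]$ is left t-exact on them. By Theorem \ref{criterion}, $f^R[-d]$ is left t-exact. Thus $f[d]$ is right t-exact.
\end{proof}

\section{Generation}\label{s:generation}

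\subsection{Three auxiliary lemmas}

Let $\Gamma^R$ be the right adjoint of $\Gamma$. We do not assume that it is continuous.

\begin{lemma}\label{thick}
Every $\sG\in\sB$ lies in the thick subcategory generated by $q^*q_*\sG$.
\end{lemma}

\begin{proof}
The scheme $S\times_{\sY\times\mathbb A^\infty}S$ is affine. Its quasi-coherent sheaves act as endofunctors of $\sB$, with the structure sheaf acting as $q^*q_*$ and the structure sheaf of the diagonal acting as the identity. The latter sheaf is perfect, because $q$ is smooth.
\end{proof}

\begin{lemma}\label{bounded}
We have
\[
\sB^c\subset\sB^+,\qquad \Gamma(\sB^+)\subset\gmod_{S,\nv}^+,\qquad \Gamma^R(\gmod_{S,\nv}^+)\subset\sB^+.
\]
On bounded below objects, $\Gamma^R$ commutes with operations.
\end{lemma}

\begin{proof}
For $\sF\in D(Y)$ compact, the D-module underlying $q_*q^*(\sF\boxtimes\sO)$ is $\sF\star\sZ(\res_*\sO_S)$. It is bounded below by Lemma \ref{ab}, as convolution with a compact object is left t-exact up to shift \cite[Lemma 7.1]{RY}. This gives the first inclusion. The second follows from Lemmas \ref{thick} and \ref{amplitude}. The functor $q_*\Gamma^R$ is right adjoint to $\Gamma q^*$, so it sends degrees $\ge0$ to degrees $\ge-d$. This gives the third.

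For an operation $\sK$, let $\Theta(M)\in\sB'$ be the image under $q_*$ of the cone of the natural map
\[
\sK\star\Gamma^RM\to\Gamma^R(\sK\star M).
\]
The functor $\Theta$ sends degrees $\ge0$ to degrees $\ge-d-1$. It vanishes on the image of $i^!$, since $\Gamma^Ri^!$ is the continuous right adjoint of $i_*\Gamma$. By Lemma \ref{cobar}(1), for each $M$ in degrees $\ge0$ we have $\Theta(M)\simeq\Theta(M_1)[-1]$, with $M_1$ again in degrees $\ge0$. Iterating gives $\Theta(M)=0$.
\end{proof}

\begin{lemma}\label{conservative}
The functor $\Gamma$ is conservative on $\sB^+$.
\end{lemma}

\begin{proof}
Let $\sG\in\sB^+$ be nonzero. Let $\sF$ be the pullback to $G((t))/I_0$ of the D-module underlying $q_*\sG$. Let $M$ be the convolution of $\sF$ with the module induced from the trivial character of $\on{Lie}I_0$. This is the complex of global sections of $\sF$. It is bounded below and supported on $\Op^{\le1}$.

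We claim $M\ne0$. The lowest cohomology of $\sF$ contains a nonzero quasi-coherent sheaf on a closed subscheme of finite type. The preimage of this subscheme in $G((t))$ is affine, so the pulled back sheaf has nonzero sections. As $I_0$ is prounipotent, it has nonzero invariant sections, which proves the claim.

By Theorem \ref{generic}, there is an operation $\sK$ with values in $\Whit^{\le1}$ such that $\sK\star M\ne0$. The passage from $\sG$ to $M$ is equivariant, so $\sK\star\sG\ne0$. By Lemma \ref{whitlemma}, $\sK\star\Gamma\sG=\Gamma(\sK\star\sG)\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
For $M\in\gmod_{S,\nv}^+$, let $E(M)$ be the cone of $\Gamma\Gamma^RM\to M$. By Lemma \ref{bounded}, it is bounded below and $E$ commutes with operations. By Lemma \ref{whitlemma}, $E$ vanishes on bounded below objects of $\Whit^{\le1}$. So $\sK\star i_*E(M)=0$ for every operation $\sK$ with values in $\Whit^{\le1}$. Theorem \ref{generic} now gives $E(M)=0$. Together with Lemma \ref{conservative}, this proves $\sB^+\simeq\gmod_{S,\nv}^+$.

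In particular, $\Gamma$ is fully faithful on $\sB^c$. Let $M\in\gmod_S^c$. The functor $\Hom(M,i^!-)=\Hom(i_*M,-)$ is continuous, and $M$ is bounded. By iterating Lemma \ref{cobar}(1), we see that $\Hom(M,-)$ commutes with filtered colimits of objects in degrees $\ge0$.

Let $\eta:\sB\to\on{Vect}$ be the continuous functor that agrees with $\Hom(M,\Gamma-)$ on compact objects, and consider the natural map
\[
\eta(\sG)\to\Hom(M,\Gamma\sG).
\]
It is an isomorphism for $\sG=q^*\sF$ with $\sF\in\sB'^+$. Indeed, $\sF$ is a filtered colimit of compact objects that are uniformly bounded below, and $\Gamma q^*$ is left t-exact. By Lemma \ref{thick}, the map is an isomorphism for all $\sG\in\sB^+$.

Taking $\sG=\Gamma^RM$, we find that the isomorphism $M\simeq\Gamma\Gamma^RM$ factors through the image of a compact object. So $M$ is a retract of an object of $\Gamma(\sB^c)$. As $\sB^c$ is idempotent complete, we get $\sB^c\simeq\gmod_S^c$.

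It remains to prove t-exactness in case $(\Gr)$, where $d=0$. By Lemma \ref{amplitude}, $\Gamma$ is right t-exact. It is t-exact on $\Whit^{\le1}(\sB)=\QCoh(S)$, and it preserves bounded below objects. So it is left t-exact on $I_0$-invariants by Lemma \ref{transfer}, and left t-exact by Theorem \ref{criterion}. Being also conservative on $\sB^+$, it identifies the connective objects of $\sB^c$ with those of $\gmod_S^c$. These objects generate the t-structures on $\sB$ and $\gmod_S$.
\end{proof}

\end{document}
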